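\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\bff}{\mathbf f}
\newcommand{\by}{\mathbf y}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Mat}{Mat}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

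\begin{document}
\title[Rigidity and nonabelian purity]{On rigidity and nonabelian purity over complete intersections of mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{rigidity, complete intersection, perfectoid ring, vector bundle, purity}
\subjclass[2020]{Primary: 13D07, 14B15; Secondary: 13A35, 14G45, 14L15.}

\begin{abstract}
Over a local complete intersection of characteristic $p$, the vanishing of one Tor module against Frobenius forces finite projective dimension. We find a replacement for this rigidity in mixed characteristic. It implies that a vector bundle on the punctured spectrum of any local complete intersection of dimension at least three is trivial as soon as it becomes trivial on a proper surjective cover. Purity follows for torsors under all finite flat group schemes, commutative or not. The case of line bundles is Gabber's conjecture, proved by \v{C}esnavi\v{c}ius and Scholze. We also show that the absolute integral closure is strongly rigid over a complete intersection domain that is complete, has an isolated singularity, and has a perfect residue field of positive characteristic.
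\end{abstract}

\maketitle

\section{Introduction}

Complete intersections stand out among Gorenstein local rings in two ways. Their modules of finite projective dimension are unusually easy to recognize, and their punctured spectra carry very few coverings and line bundles. In characteristic $p$ the Frobenius endomorphism ties these two properties together. This article establishes such a tie in mixed characteristic, and carries it from line bundles to bundles of any rank.

We begin with some history. The homological property is the following theorem \cite{AM,D2}.

\begin{thm}[Avramov--Miller, Dutta]\label{AMD}
Suppose $R$ is a local complete intersection of characteristic $p$, and let ${}^{f^n}\!R$ be $R$ viewed as a module through the $n$th power of Frobenius. A finitely generated module $M$ with $\Tor^R_i(M,{}^{f^n}\!R)=0$ for a single pair $i,n>0$ has finite projective dimension.
\end{thm}

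Dao, Li and Miller \cite{DLM} call a module with this property of ${}^{f^n}\!R$ \emph{strongly rigid}. They deduced from Theorem~\ref{AMD} that the Picard group of the punctured spectrum $U$ has no $p$-torsion when $\dim R\ge3$. This gives the characteristic $p$ case of Gabber's conjecture that $\Pic(U)$ is torsion-free for every such complete intersection; that case is also in \cite{Gab}. Dao \cite{Dao} then settled the conjecture for hypersurfaces. \v{C}esnavi\v{c}ius and Scholze \cite{CS} proved it in general, as a consequence of purity for the flat cohomology of \emph{commutative} finite flat group schemes. Their proof rests on prismatic Dieudonn\'e theory, for which commutativity is essential.

For noncommutative groups, purity of torsors is known when the group is \'etale \cite[X.3.4]{SGA2} or the scheme is regular \cite{MB,Mar}. See also \cite{Bas} for projective complete intersections over a field, and \cite{Nor} for purity on normal schemes. For vector bundles on $U$ there are triviality criteria in terms of the depth of the endomorphism ring, due to Dao \cite{Dao} for three-dimensional hypersurfaces and to \v{C}esnavi\v{c}ius \cite{Ce} in dimension at least four. On the homological side, Bhatt, Iyengar and Ma \cite{BIM} showed that perfectoid algebras detect finite projective dimension, given a range of vanishing Tor modules.

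Our main result is proved in Section~\ref{bundles}.

\medskip
\noindent\textbf{Theorem~\ref{main}.} \emph{Let $R$ be a local complete intersection of dimension at least $3$, and $E$ a vector bundle on its punctured spectrum $U$. If $E$ becomes trivial on some proper surjective $U$-scheme, then $E$ is trivial.}
\medskip

There is no assumption on the characteristic, and $R$ need not be reduced. A torsion line bundle is trivial on its cyclic cover, so Gabber's conjecture is a special case. The structure sheaf of a torsor is trivial on the torsor itself, and this leads to the following.

\medskip
\noindent\textbf{Corollary~\ref{torsors}.} \emph{Let $X$ be a Noetherian scheme and $Z$ a closed subset such that $\cO_{X,z}$ is a complete intersection of dimension at least $3$ for each $z\in Z$. For every finite locally free $X$-group scheme $\cG$, restriction is an equivalence between $\cG$-torsors on $X$ and $\cG$-torsors on $X\setminus Z$.}
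\medskip

We know of no earlier result that covers singular complete intersections of mixed characteristic and arbitrary $\cG$. The same argument extends maps from $U$ to stacks with wild stabilizers; see Corollary~\ref{stacks}.

In Section~\ref{plus} we prove a counterpart of Theorem~\ref{AMD} for the absolute integral closure $R^+$.

\medskip
\noindent\textbf{Theorem~\ref{rigid}.} \emph{Let $R$ be a complete local domain which is a complete intersection, with perfect residue field of characteristic $p>0$. Let $M$ be a finitely generated module with $\pd M_\p<\infty$ for all $\p\in U$. If $\Tor_i^R(M,R^+)=0$ for one $i>0$, then $\pd M<\infty$. In particular, $R^+$ is strongly rigid when $R$ has an isolated singularity.}
\medskip

In characteristic $p$ these results are close to Theorem~\ref{AMD} and its asymptotic form in \cite{DS}. The substance lies in mixed characteristic.

Both theorems come from a criterion proved in Section~\ref{criterion}. Write $R$ as a regular ring modulo $f_1,\dots,f_c$. As in \cite{CS}, we use Andr\'e's lemma to adjoin all $p$-power roots of the $f_i$, and kill them to reach a perfectoid ring. Over that ring the homology of interest is almost zero. To return to $R$ we construct a length function on a flat cover of the regular ring, and apply Dutta's filtration argument \cite{D1,D2}. No flat cohomology or Dieudonn\'e theory is used. Section~\ref{examples} discusses the hypotheses.

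We now fix notation. Local rings are commutative and Noetherian. The ring $R$ is local, with maximal ideal $\m$, residue field $k$, dimension $d$ and punctured spectrum $U$. For an $R$-algebra $C$, the preimage of $U$ in $\Spec C$ is $U_C$. Length is denoted by $\ell$, and $q$ is always a power of $p$. A module $X$, not necessarily finitely generated, is \emph{big Cohen--Macaulay} if $X\ne\m X$ and some system of parameters is $X$-regular. It is \emph{balanced} if every system of parameters is. Perfectoid rings are the integral perfectoid rings of \cite[\S2.1]{CS}; they include the perfect rings of characteristic $p$.

\section{A substitute for the Frobenius endomorphism}\label{criterion}

In this section $k$ is perfect of characteristic $p>0$, the ring $Q=W(k)[[x_1,\dots,x_s]]$ has maximal ideal $\n$, and $R=Q/(\bff)$ for a regular sequence $\bff=f_1,\dots,f_c$ in $\n$. We assume $d\ge1$. Every complete intersection that is complete with residue field $k$ has such a presentation. The element $p$ may be zero or a zerodivisor in $R$.

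We collect the results that will be quoted.

\begin{fact}\label{perfd}
\begin{enumerate}
\item Perfectoid rings are reduced. Products of perfectoid rings are perfectoid, as are their $p$-adically completed tensor products over a perfectoid ring. So is the $p$-adic completion of the quotient of a perfectoid ring by an ideal generated by compatible systems of $p$-power roots \cite[\S2.1, Prop.~2.1.11]{CS}.
\item Every perfectoid ring $C$ maps to a product $C'$ of perfectoid valuation rings in such a way that $C$ is the equalizer of the two maps $C'\to C'\widehat\otimes_CC'$. This is descent for a $p$-complete arc cover; see \cite[\S2.2]{CS} and \cite[Prop.~8.10]{BS}.
\item There is a perfectoid $Q$-algebra $S$ with the following properties. Every monic polynomial over $Q$ splits into linear factors over $S$. Every element of $Q$ has a compatible system of $p$-power roots in $S$. For each $n\geq1$, the ring $S/\n^nS$ is a nonzero filtered colimit of syntomic $Q/\n^n$-algebras.
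\end{enumerate}
\end{fact}

Part (3) is Andr\'e's flatness lemma \cite{An}, in the refined form of \cite[Thm.~2.3.4]{CS} and \cite[Thm.~7.14, Rem.~7.15]{BS}. One applies it to the $p$-adic completion of $\bigcup_qQ[p^{1/q},x_1^{1/q},\dots,x_s^{1/q}]$. Recall that syntomic means flat and finitely presented with local complete intersection fibers.

\begin{fact}\label{bigCM}
\begin{enumerate}
\item A sequence is regular on a module if and only if a given sequence of positive powers of its terms is regular \cite[Tag 07DV]{St}.
\item Over a local ring, the completion of a big Cohen--Macaulay module at the maximal ideal is balanced big Cohen--Macaulay \cite[8.5.3]{BH}.
\item If $X$ is balanced big Cohen--Macaulay and $M$ is finitely generated of finite projective dimension, then $\Tor_i(M,X)=0$ for $i>0$ \cite[\S9.1]{BH}. In particular $X$ is flat if the ring is regular.
\end{enumerate}
\end{fact}

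Fix $S$, and fix compatible roots $a^{1/q}\in S$ for each $a\in Q$. When we take roots of an element of $R$, a lift to $Q$ is understood. Let $B$ be the $p$-adic completion of $S/(\bff^{1/q}:q\ge1)$. It is a perfectoid $R$-algebra.

\begin{defn}
A \emph{test module} is a $B$-module which, as an $R$-module, is $\m$-adically complete and big Cohen--Macaulay.
\end{defn}

\begin{defn}
A complex $G=(G_2\xrightarrow{\partial_2}G_1\xrightarrow{\partial_1}G_0)$ of finite free $R$-modules is \emph{split on $U$} if the ideal
\[
\mathfrak a(G)=\{x\in R\mid x\cdot\mathrm{id}_{G_1}=\partial_2h+h'\partial_1\text{ for some $R$-linear maps }h,h'\}
\]
contains a power of $\m$.
\end{defn}

The formation of $\mathfrak a(G)$ commutes with localization. So if a finitely generated module is locally free on $U$, any three consecutive terms of its resolution by finite free modules, or of the dual complex, are split on $U$. An element $x\in\mathfrak a(G)$ kills $H_1(G\otimes X)$ for every module $X$. It also satisfies $x\partial_1=\partial_1h'\partial_1$, so multiplication by $x$ on $\coker\partial_1$ factors through a free module.

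\begin{lemma}\label{embed}
Let $G$ be split on $U$, and let $\by\subset\mathfrak a(G)$ be regular on an $R$-module $X$. Then $H_1(G\otimes X)\to H_1(G\otimes X/\by X)$ is injective. If $X$ is big Cohen--Macaulay, with $\m$-adic completion $\widehat X$, then $H_1(G\otimes X)\to H_1(G\otimes\widehat X)$ is injective.
\end{lemma}

\begin{proof}
The kernel of $H_1(G\otimes X)\to H_1(G\otimes X/y_1X)$ is $y_1H_1(G\otimes X)=0$. Iterating gives the first claim. For the second, take for $\by$ high powers of an $X$-regular system of parameters, and use $X/\by X=\widehat X/\by\widehat X$.
\end{proof}

The next lemma is a version of the Riemann extension theorem for perfectoid rings. It is a special case of results in \cite[\S8]{BS}, and we include the short proof.

\begin{lemma}\label{riemann}
Let $C$ be perfectoid and $g\in C$. The ideal $\sqrt{gC}$ maps injectively to $C[1/g]$. Its image is stable under multiplication by every element of $C[1/g]$ that is integral over $C$.
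\end{lemma}

\begin{proof}
An element of $\sqrt{gC}$ killed by a power of $g$ is nilpotent, hence zero. Now let $h=a/g^n$ be integral over $C$ and let $\gamma\in\sqrt{gC}$. Take $C'=\prod V_i$ as in Fact~\ref{perfd}(2). If $g\ne0$ in $V_i$, the image of $h$ lies in $V_i$, since $V_i$ is integrally closed. Let $h'\in C'$ have these images as components, and component $0$ where $g=0$. Then $g^{n+1}h'=ga$.

Hence $\delta=h'\otimes1-1\otimes h'$ is killed by $g^{n+1}$ in the reduced ring $C'\widehat\otimes_CC'$, and so $\gamma\delta=0$. Thus $\gamma h'$ belongs to $C$, and its image in $C[1/g]$ is $\gamma h$. The same argument for $h^2$ gives $\gamma h'^2\in C$. Therefore $(\gamma h')^2\in\gamma C$, and $\gamma h'\in\sqrt{gC}$.
\end{proof}

We need to measure modules built from $S$. To do so we let $S$ act on a ring of matrices of infinite size.

\begin{lemma}\label{length}
There are a noncommutative $Q$-algebra $\Lambda$, flat over $Q$, and a $Q$-algebra homomorphism $S\to\Lambda$ with the following property. The right $\Lambda$-modules killed by a power of $\n$ carry an isomorphism invariant $\lambda$, with values in $[0,\infty]$, which is additive on short exact sequences and has $\lambda(\Lambda/\n\Lambda)=1$.
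\end{lemma}

\begin{proof}
Consider the directed set of pairs $\alpha=(\Sigma,n)$, where $\Sigma\subset S$ is a finitely generated $Q$-subalgebra and $n\ge1$. The map $\Sigma\to S/\n^nS$ factors through a nonzero syntomic $Q/\n^n$-algebra. Localize that algebra at a maximal ideal, and factor out lifts of a system of parameters of the Cohen--Macaulay fiber. The result is a free $Q/\n^n$-algebra of some finite rank $\rho_\alpha>0$. Its regular representation gives a homomorphism $\Sigma\to\Mat_{\rho_\alpha}(Q/\n^n)$.

Choose an ultrafilter $\cU$ containing all sets $\{\alpha\ge\alpha_0\}$, and let $\Lambda$ be the $\n$-adic completion of the ultraproduct $\prod_\cU\Mat_{\rho_\alpha}(Q)$. The ultraproduct is big Cohen--Macaulay over $Q$, so $\Lambda$ is flat by Fact~\ref{bigCM}. We have
\[
\Lambda_n:=\Lambda/\n^n\Lambda=\textstyle\prod_\cU\Mat_{\rho_\alpha}(Q/\n^n).
\]
The homomorphisms above give compatible maps $S\to\Lambda_n$, and thus $S\to\Lambda$.

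By Morita equivalence, a right $\Mat_\rho(Q/\n^n)$-module of $Q$-length at most $b\rho^2$ is generated by $b$ elements, for any integer $b$. The kernel of a map $\Lambda_n^a\to\Lambda_n^{a'}$ is an ultraproduct of kernels, so it is generated by $a\,\ell(Q/\n^n)$ elements. Hence $\Lambda_n$ is right coherent.

A finitely presented $\Lambda_n$-module $P$ is an ultraproduct of modules $P_\alpha$ presented by matrices of a fixed size. Set
\[
\lambda(P)=\lim_\cU\ \ell_Q(P_\alpha)/\rho_\alpha^2<\infty .
\]
Maps between finitely presented modules are given by matrices, so they too are ultraproducts. By \L o\'s's theorem $\lambda$ is well defined and additive on these modules. Clearly $\lambda(\Lambda_1)=1$.

We extend $\lambda$ in the way Faltings \cite{Fa} extends normalized length; see also \cite[\S2]{CLMST}. For a finitely generated module $H$, take the infimum of $\lambda(P)$ over finitely presented $P$ mapping onto $H$. For an arbitrary module, take the supremum over its finitely generated submodules. The result does not depend on $n$.

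To check additivity, let $K\subset K'\subset P$ with $P$ finitely presented, and let $K_1$ run over the finitely generated submodules of $K$. A surjection from a finitely presented module onto $P/K$ lifts to a surjection onto some $P/K_1$. So the infimum attached to $P/K$ is $\lambda(P)-\lambda(K)$. If $P_1\subset K'$ is finitely generated, coherence gives
\[
\lambda(P_1)+\lambda(K_1)=\lambda(P_1+K_1)+\lambda(P_1\cap K_1).
\]
Passing to the limit over $K_1$, the infimum attached to $P_1/(P_1\cap K)$ is $\lambda(P_1+K)-\lambda(K)$. Taking the supremum over $P_1$ yields
\[
\lambda(K'/K)=\lambda(K')-\lambda(K).
\]
This shows that the definitions are consistent, and that $\lambda$ is additive on exact sequences with finitely generated middle term. The general case follows by taking suprema over the finitely generated submodules of the middle term.
\end{proof}

Let $S$ act on $\Lambda$ from the left, and put
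\[
A_q=\Lambda/(\bff^{1/q})\Lambda .
\]
This is an $R$-module and an $S$-$\Lambda$-bimodule. It will play the part of ${}^{f^n}\!R$. Regular sequences in $\n$ are regular on $\Lambda$ in any order, and by Fact~\ref{bigCM}(1) so are their roots. The usual filtrations by monomials in the roots give the following.
\begin{enumerate}
\item[(a)] $A_1=\Lambda\otimes_QR$ is flat over $R$, and $\lambda(H\otimes_RA_1)=\ell(H)$ for every $R$-module $H$ of finite length.
\item[(b)] For $q_0\le q$, the bimodule $A_{q_0}$ has a filtration with $(q/q_0)^c$ factors isomorphic to $A_q$. The top factor is the natural quotient.
\item[(c)] If $z_1,\dots,z_d$ is a system of parameters of $R$ and $q_1,\dots,q_d$ are powers of $p$, then $z_1^{1/q_1},\dots,z_d^{1/q_d}$ is regular on $A_q$ and
\[
\lambda\bigl(A_q/(z_1^{1/q_1},\dots,z_d^{1/q_d})A_q\bigr)=\frac{\ell(R/(z_1,\dots,z_d))}{q^c\,q_1\cdots q_d}.
\]
\end{enumerate}

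\begin{thm}\label{engine}
Let $G$ be split on $U$. Suppose there is a nonzerodivisor $g\in\m$ such that $g^{1/q}H_1(G\otimes_RY)=0$ for every $q$ and every test module $Y$. Then $H_1(G)=0$, and $N=\coker\partial_1$ has finite projective dimension.
\end{thm}

\begin{proof}
Choose a system of parameters $\by=y_1,\dots,y_d$ in $\mathfrak a(G)$ such that $g,y_2,\dots,y_d$ is also a system of parameters. Write $T_q=H_1(G\otimes A_q)$.

Fix a power $r$ of $p$ and put $\gamma=g^{1/r}$. We first show that $\gamma T_q=0$ for all large $q$. The module $\Pi=\prod_qA_q/\bigoplus_qA_q$ is big Cohen--Macaulay by (c), and is killed by all the roots $f_i^{1/q}$. Its $\m$-adic completion is therefore a test module. By the hypothesis and Lemma~\ref{embed}, $\gamma$ kills
\[
H_1(G\otimes\Pi)=\textstyle\prod_qT_q\big/\bigoplus_qT_q ,
\]
which proves the claim.

Take such a $q$. Let $W=G_1\otimes A_q/\by A_q$, which has finite $\lambda$. Let $Z\subset W$ be the image of the cycles of $G_1\otimes A_q$. By Lemma~\ref{embed}, $T_q$ is a quotient of $Z$, hence of $Z/\gamma Z$. Additivity and (c) give
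\[
\lambda(T_q)\le\lambda(Z/\gamma Z)=\lambda(0:_Z\gamma)\le\lambda(0:_W\gamma)=\lambda(W/\gamma W)\le\frac{b}{r\,q^c},
\]
where $b=\operatorname{rank}(G_1)\cdot\ell(R/(g,y_2,\dots,y_d))$. For any $q_0\le q$, the filtration (b) and the long exact sequences of homology now give
\[
\lambda(T_{q_0})\le(q/q_0)^c\lambda(T_q)\le\frac b{r\,q_0^c}.
\]
Here $r$ is arbitrary, so $\lambda(T_{q_0})=0$ for every $q_0$. For $q_0=1$, property (a) shows that $H_1(G)=0$.

Thus $G$ begins a free resolution of $N$, and $\lambda(\Tor_1^R(N,A_q))=0$ for all $q$. All higher Tor modules of $N$ are killed by $\mathfrak a(G)$, so $\lambda$ is defined on those that occur below. Let $J$ be the kernel of $A_1\to A_q$. It has a finite filtration by copies of $A_q$, and $\Tor^R_{i+1}(N,A_q)\cong\Tor^R_i(N,J)$ for $i\ge1$ because $A_1$ is flat. By induction,
\begin{equation}\label{null}
\lambda(\Tor_i^R(N,A_q))=0\quad\text{for all $i\ge1$ and all $q$}.
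\end{equation}

The image of $\n$ in $S/(\bff^{1/q},\by^{1/q}:q\ge1)$ is nilpotent. This ring is therefore $p$-adically complete, hence perfectoid, hence reduced. So the image of $\n$ is zero, and $\n\subset(\bff^{1/q},\by^{1/q})S$ for some $q$. For this $q$ the module $V=A_q/(\by^{1/q})A_q$ is killed by $\m$, and $\lambda(V)>0$ by (c). Factoring out the $d$ elements $y_j^{1/q}$ one at a time, we obtain $\lambda(\Tor^R_{d+1}(N,V))=0$ from \eqref{null}. But $\Tor_{d+1}^R(N,V)\cong V^\beta$, where $\beta$ is the $(d+1)$st Betti number of $N$. Hence $\beta=0$.
\end{proof}

The last step, in which a quotient by parameters becomes a vector space, follows Koh and Lee \cite{KL}.

\section{Strong rigidity of the absolute integral closure}\label{plus}

We keep the setting of Section~\ref{criterion} and assume that $R$ is a domain. The proof of the next result uses the diagonal idempotent familiar from almost purity \cite{Fa}.

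\begin{prop}\label{plusprop}
Let $G$ be split on $U$. If $H_1(G\otimes R^+)=0$, then $H_1(G)=0$ and $\coker\partial_1$ has finite projective dimension.
\end{prop}

\begin{proof}
Choose a power series ring $D\subset R$, over $W(k)$ or over $k$, such that $R$ is finite and generically \'etale over $D$. In characteristic $p$ this is possible by \cite[Thm.~7.1]{GO}. Pick a nonzero nonunit $g\in D$ with $R[1/g]$ \'etale over $D[1/g]$.

Let $a_1,\dots,a_d$ be the variables of $D$, together with $p$ in mixed characteristic. The rings $D_q=D[a_1^{1/q},\dots,a_d^{1/q}]\subset D^+$ are regular. Call their union $D_\infty$. The roots of the $a_j$ in $B$ define a $D$-algebra map $D_\infty\to B$. The $p$-adic completions of $D_\infty$ and $D^+$ are perfectoid \cite[\S3]{BIM}. So the $p$-adic completion $C$ of $D^+\otimes_{D_\infty}B$ is perfectoid.

Let $\sigma$ run over the finitely many $D$-algebra maps $R\to D^+$. Then
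\[
(D^+\otimes_DR)[1/g]=\textstyle\prod_\sigma D^+[1/g],
\]
and the corresponding idempotents $e_\sigma$ map to $C[1/g]$. Fix $\gamma=g^{1/q}\in B$. By Lemma~\ref{riemann} there are elements $\varepsilon_\sigma\in\sqrt{gC}$ with images $\gamma e_\sigma$. By the injectivity in that lemma, the identities
\begin{equation}\label{idem}
\textstyle\sum_\sigma\varepsilon_\sigma^2=\gamma^2,\qquad
\varepsilon_\sigma\,(\sigma(x)\otimes1-1\otimes x)=0\quad(x\in R)
\end{equation}
hold in $C$.

Each $\sigma$ makes $D^+$ an absolute integral closure of $R$. Thus the complex $G^\sigma=G\otimes_{R,\sigma}D^+$ has $H_1(G^\sigma)=0$. Choose a system of parameters $\by\subset\mathfrak a(G)$ and $n\geq1$ with $p^n\in(\by)$. We claim that
\begin{equation}\label{zero}
H_1(G^\sigma/p^{2n})\longrightarrow H_1(G^\sigma/p^n)\quad\text{is zero}.
\end{equation}
This is clear if $p=0$ in $R$. Otherwise write $p^n\partial_1=\partial_1h'\partial_1$, and suppose $\partial_1v=p^{2n}w$ in $G^\sigma$. Then $v-p^nh'w$ is killed by $p^n\partial_1$. It is therefore a cycle, hence a boundary, which proves \eqref{zero}.

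Now let $Y$ be a test module. It is a complete big Cohen--Macaulay module over each $D_q$, so it is flat over $D_\infty$ by Fact~\ref{bigCM}. The module $\Omega=(D^+/p^{2n})\otimes_{D_\infty}Y$ is a $C$-module. On $G\otimes_R\Omega$ we have the differential $\partial$, whose entries act through $Y$. On the same modules we have the differential $\partial^\sigma$, whose entries act through $\sigma$. By \eqref{idem}, $\varepsilon_\sigma\partial=\varepsilon_\sigma\partial^\sigma$.

Let $z\in G_1\otimes Y$ be a cycle. Then $\varepsilon_\sigma z$ is a cycle for $\partial^\sigma$. By \eqref{zero} and the flatness of $Y$, we have $\varepsilon_\sigma z\equiv\partial^\sigma w_\sigma$ modulo $p^n$ for some $w_\sigma$. Multiply by $\varepsilon_\sigma$ and sum over $\sigma$ to get
\[
\gamma^2z\equiv\partial\bigl(\textstyle\sum_\sigma\varepsilon_\sigma w_\sigma\bigr)\pmod{p^n}.
\]
The maps $D_q\to D^+$ are pure by the direct summand theorem \cite{Ho,An}, so $D_\infty\to D^+$ is pure. It follows that $\gamma^2z$ is already a boundary in $G\otimes Y/p^nY$, and hence in $G\otimes Y/\by Y$. By Lemma~\ref{embed}, $\gamma^2H_1(G\otimes Y)=0$.

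Since $g^{1/q}$ is a multiple of $(g^{1/pq})^2$, every root $g^{1/q}$ kills $H_1(G\otimes Y)$. Theorem~\ref{engine} completes the proof.
\end{proof}

We shall use that $R^+$ is a big Cohen--Macaulay $R$-module. This is due to Hochster and Huneke \cite{HH} in characteristic $p$, and to Bhatt \cite{Bh} in mixed characteristic, where systems of parameters beginning with $p$ are regular. It is not needed for Theorem~\ref{main}.

\begin{thm}\label{rigid}
Let $R$ be a complete local domain which is a complete intersection, with perfect residue field of characteristic $p>0$. Let $M$ be a finitely generated module with $\pd M_\p<\infty$ for all $\p\in U$. If $\Tor_i^R(M,R^+)=0$ for one $i>0$, then $\pd M<\infty$. In particular, $R^+$ is strongly rigid when $R$ has an isolated singularity.
\end{thm}

\begin{proof}
We may assume $d\ge1$. As in \cite{DLM}, take an Auslander--Buchweitz sequence \cite{AB}
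\[
0\to M\to P\to N\to0
\]
with $\pd P<\infty$ and $N$ maximal Cohen--Macaulay. The hypothesis on $M$ makes $N$ locally free on $U$. Let $X$ be the $\m$-adic completion of $R^+$, and consider
\[
\Tor_{i+1}^R(N,R^+)\to\Tor_{i+1}^R(N,X)\to\Tor_i^R(M,X).
\]
The first map is injective by Lemma~\ref{embed}. The second is injective because $\Tor^R_{i+1}(P,X)=0$ by Fact~\ref{bigCM}. The composite factors through $\Tor^R_i(M,R^+)=0$, so $\Tor_{i+1}^R(N,R^+)=0$. Apply Proposition~\ref{plusprop} to the terms of degree $i+2$, $i+1$, $i$ in a free resolution of $N$. It shows that $N$ has finite projective dimension, and then so does $M$.
\end{proof}

\section{Vector bundles and torsors on the punctured spectrum}\label{bundles}

Let $R$ be Cohen--Macaulay with $d\ge3$, and let $E$ be a vector bundle on $U$. The module $M=\Gamma(U,E)$ is finitely generated and reflexive, and $E$ is trivial exactly when $M$ is free. Dualizing a resolution of $M^*$ by finite free modules gives a complex
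\[
F=(F^0\to F^1\to F^2\to\cdots)
\]
with $H^0(F)=M$. On $U$ it is a locally split resolution of $E$. For a big Cohen--Macaulay module $Y$ we have $H^0(U,Y)=Y$ and $H^j(U,Y)=0$ for $0<j<d-1$. The hypercohomology spectral sequence therefore gives natural isomorphisms
\begin{equation}\label{hyper}
H^i(F\otimes Y)\cong H^i(U,E\otimes Y)\qquad(i\le d-2).
\end{equation}

The following lemma says that a finite cover of $\Spec R$ almost has a section over $B$.

\begin{lemma}\label{section}
In the setting of Section~\ref{criterion}, let $R'$ be a finite $R$-algebra with $\Spec R'\to\Spec R$ surjective. There is a nonzerodivisor $g\in\m$ with the following property. For each $\gamma=g^{1/q}$ there is an $R$-linear map $\varphi\colon R'\to B$ such that
\[
\varphi(1)=\gamma\qquad\text{and}\qquad\varphi(a)\varphi(b)=\gamma\,\varphi(ab)\quad(a,b\in R').
\]
\end{lemma}

\begin{proof}
Choose a monic polynomial $\Phi$ over $Q$ that kills each member of a finite generating set of $R'$. Let $Q_0$ be the universal splitting algebra of $\Phi$. It is finite and free over $Q$, and it maps to $S$. Since $B$ is reduced, $R_0=(Q_0/\bff Q_0)_{\mathrm{red}}$ maps to $B$.

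The total ring of fractions $K$ of $R$ is Artinian, so $R_0\otimes_RK$ is a finite product of fields $L$. Each ring $R'\otimes_RL$ is nonzero and is generated by roots of $\Phi$, which splits over $L$. Its residue fields are therefore equal to $L$. This gives an $R$-algebra map $R'\to R_0\otimes_RK$. It factors through $R_0[1/g]$ for some nonzerodivisor $g\in\m$, and we obtain $\psi\colon R'\to B[1/g]$.

The image of $\psi$ is integral over $B$. By Lemma~\ref{riemann} there is a unique $\varphi(a)\in\sqrt{gB}$ with image $\gamma\psi(a)$. Linearity and the stated identities are equations in $\sqrt{gB}$, and they hold after inverting $g$.
\end{proof}

\begin{thm}\label{main}
Let $R$ be a local complete intersection of dimension at least $3$, and $E$ a vector bundle on its punctured spectrum $U$. If $E$ becomes trivial on some proper surjective $U$-scheme, then $E$ is trivial.
\end{thm}

\begin{proof}
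There is a flat local map from $R$ to a complete local ring with algebraically closed residue field, whose maximal ideal is generated by $\m$. That ring is again a complete intersection of dimension $d$, and freeness of $M$ can be tested over it. So assume that $R$ is complete and $k$ is algebraically closed.

By the projection formula, $E$ is trivial on the Stein factorization of the given $U$-scheme. By Zariski's main theorem, this finite $U$-scheme is $U_{R'}$ for a finite $R$-algebra $R'$. The map $\Spec R'\to\Spec R$ is surjective. Let $r$ be the rank of $E$.

\smallskip
\emph{Residue characteristic $p>0$.} Take $g$, $\gamma$ and $\varphi$ as in Lemma~\ref{section}. Let $u\colon\cO_U^r\otimes R'\to E\otimes R'$ be a trivialization, with inverse $w$. On an affine open set where $E$ is free, $u$ and $w$ are mutually inverse matrices over a localization of $R'$. Apply $\varphi$ to their entries. Since $\varphi$ is $R$-linear, the resulting matrices glue to maps
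\[
\varphi(u)\colon\cO_U^r\otimes B\to E\otimes B,\qquad
\varphi(w)\colon E\otimes B\to\cO_U^r\otimes B,
\]
and $\varphi(u)\varphi(w)=\gamma\varphi(uw)=\gamma^2$.

Let $Y$ be a test module and $1\le i\le d-2$. Multiplication by $\gamma^2$ on $H^i(U,E\otimes Y)$ factors through $H^i(U,Y)^r=0$. As $q$ is arbitrary, \eqref{hyper} shows that every $g^{1/q}$ kills $H^i(F\otimes Y)$. Apply Theorem~\ref{engine} to $F^{i-1}\to F^i\to F^{i+1}$ for each such $i$. We find that
\[
0\to M\to F^0\to\cdots\to F^{d-1}\to N\to0
\]
is exact, where $N=\coker(F^{d-2}\to F^{d-1})$, and that $\pd N<\infty$. Then $\pd N\le d$, so the $d$th syzygy $M$ is free.

\smallskip
\emph{Residue characteristic $0$.} We reduce to characteristic $p$ by ultraproducts, as in \cite{AS}. Write $R=Q/(\bff)$, where now $Q=k[[x]]$, $x=x_1,\dots,x_s$, and $\bff$ is a regular sequence.

Let $\Sigma\subset Q$ be a finitely generated $\mathbb Z[x]$-subalgebra. The map $\mathbb Q[x]\to Q$ is regular. By Popescu's theorem \cite[Tag 07GC]{St} and spreading out, $\Sigma\to Q$ factors through a smooth $\mathbb Z[x]$-algebra $T$. The ring $T/(x)$ is nonzero, so it maps onto a finite field $\kappa_\Sigma$. By smoothness this map lifts to a $\mathbb Z[x]$-algebra map $T\to Q_\Sigma:=\kappa_\Sigma[[x]]$. An ultrafilter on the directed set of all $\Sigma$, containing its tails, now gives a $\mathbb Z[x]$-algebra map
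\[
Q\longrightarrow Q_*=\textstyle\prod_\cU Q_\Sigma .
\]
A system of parameters of $Q$ generates an ideal lying between $(x)$ and a power of $(x)$. These containments are finitely many equations, so it maps to a system of parameters of almost every $Q_\Sigma$. Thus $Q_*$ is balanced big Cohen--Macaulay, and is faithfully flat over $Q$.

A presentation matrix of a finitely generated $Q$-module $H$ defines modules $H_\Sigma$ with $H\otimes_QQ_*=\prod_\cU H_\Sigma$. Maps transfer in the same way. By faithful flatness and \L o\'s's theorem, any finite list of identities between maps, exact sequences and nonvanishing statements remains true for almost all $\Sigma$.

Suppose $M$ is not free. We transfer $R$, $M$, the algebra $R'$ and the following facts.
\begin{itemize}
\item $\bff$ is a regular sequence in $(x)$, and the kernel of $R\to R'$ is nilpotent.
\item Some two elements of $\m$ form an $M$-regular sequence.
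\item For each $j$, multiplication on $M$ by a power of $x_j$ factors through a finite free $R$-module.
\item There is a surjection $R^b\to M$ whose kernel is nonzero and lies in $\m R^b$.
\item Some finitely generated $R'$-module maps to both $M\otimes R'$ and $R'^r$, with kernels and cokernels killed by a power of $\m$.
\end{itemize}
For the last item, take the preimage in $(M\otimes R')\oplus R'^r$ of the graph of $w$.

For almost all $\Sigma$, the ring $R_\Sigma$ is then a complete intersection of dimension $d$ and positive characteristic. The module $M_\Sigma$ is not free, has depth at least $2$, and defines a vector bundle on the punctured spectrum that is trivial on a finite surjective cover. This contradicts the first case.
\end{proof}

\begin{cor}\label{torsors}
Let $X$ be a Noetherian scheme and $Z$ a closed subset such that $\cO_{X,z}$ is a complete intersection of dimension at least $3$ for each $z\in Z$. For every finite locally free $X$-group scheme $\cG$, restriction is an equivalence between $\cG$-torsors on $X$ and $\cG$-torsors on $X\setminus Z$.
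\end{cor}

\begin{proof}
Let $j\colon X\setminus Z\to X$ be the inclusion. Since $X$ has depth at least $2$ along $Z$, sections of vector bundles extend uniquely across $Z$. This gives full faithfulness.

Let $P$ be a torsor on $X\setminus Z$, and regard $\cO_P$ as a vector bundle there. The sheaf $\mathcal A=j_*\cO_P$ is the double dual of any coherent extension of $\cO_P$. So it is coherent and has depth at least $2$ along $Z$. Let $X'\supset X\setminus Z$ be the open set on which $\mathcal A$ is locally free. The multiplication, the coaction and the isomorphism $\cO_P\otimes\cO_P\cong\cO_P\otimes\cO_\cG$ extend uniquely to $X'$. Hence $\Spec\mathcal A$ is a $\cG$-torsor over $X'$.

Suppose $X'\ne X$, and let $z$ be a generic point of the complement. The punctured spectrum $U$ of $\cO_{X,z}$ maps into $X'$, and $\cO_\cG$ is free over $\cO_{X,z}$. The isomorphism above shows that $\mathcal A|_U$ becomes trivial on the finite cover $\Spec\mathcal A|_U$. By Theorem~\ref{main}, $\mathcal A_z=\Gamma(U,\mathcal A)$ is free. This contradicts the choice of $z$.
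\end{proof}

The next statement is an analogue, for possibly nonreduced stabilizers, of the purity lemma of Abramovich and Vistoli \cite[Lemma~2.4.1]{AV}.

\begin{cor}\label{stacks}
Let $R$ be a local complete intersection of dimension at least $3$. Let $\cX$ be an algebraic stack that admits a finite locally free surjection $W\to\cX$ from an affine scheme. Then $\cX(R)\to\cX(U)$ is an equivalence.
\end{cor}

\begin{proof}
The scheme $W\times_\cX W$ is affine, so $\cX$ has affine diagonal. For a finite free $R$-algebra $C$ we have $\Gamma(U_C,\cO)=C$. Hence $\cX(C)\to\cX(U_C)$ is fully faithful.

Given $\xi\colon U\to\cX$, put $P=U\times_\cX W$ and $C=\Gamma(P,\cO_P)$. Then $C$ is finite over $R$, and $P=U_C$ is dense in $\Spec C$. The map $P\to W$ factors through $\Spec C$. The vector bundle $\cO_P$ on $U$ is the pullback of the bundle $\cO_W$ on $\cX$. So its pullback to $P$ extends to a projective $C$-module of constant rank, which is free because $C$ is semilocal. By Theorem~\ref{main}, $C$ is free over $R$.

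The object $\Spec C\to W\to\cX$ carries a descent datum over $U$, coming from $\xi$. By full faithfulness for $C\otimes_RC$ and $C\otimes_RC\otimes_RC$, it extends to a descent datum for $R\to C$. The descended object extends $\xi$.
\end{proof}

For domains, one cohomology group on the absolute integral closure is enough. The following plays the role of the $(S_3)$ criterion for principal ideals in \cite{DLM}, for bundles of any rank.

\begin{cor}\label{horrocks}
Let $R$ be as in Theorem~\ref{rigid}, with $d\ge3$, and let $E$ be a vector bundle on $U$. If $H^1(U,E\otimes R^+)=0$, then $\pd\Gamma(U,E)\le d-3$. When $d=3$, the bundle $E$ is trivial if and only if $H^1(U,E\otimes R^+)=0$.
\end{cor}

\begin{proof}
By \eqref{hyper}, Proposition~\ref{plusprop} applies to $F^0\to F^1\to F^2$. It shows that $\Gamma(U,E)$ is a third syzygy of a module of finite projective dimension. For the converse, note that $H^1(U,R^+)=0$.
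\end{proof}

\section{Examples and further remarks}\label{examples}

The Veronese examples of \cite{DLM} have a mixed characteristic form, which shows that the hypotheses on $R$ are needed.

\begin{eg}
Let $k$ be perfect of characteristic $p>0$ and let $d\geq2$ be even. The regular local ring
\[
T=W(k)[[u_1,\dots,u_d]]/(p-u_1^2)
\]
is graded modulo $2$, with each $u_i$ odd. Let $R$ be its even part and $M$ its odd part. Then $R$ is a quotient of a Gorenstein Veronese ring by a nonzerodivisor, so it is Gorenstein. Over $U$, the scheme $\Spec T$ is a $\mu_2$-torsor, so $R$ has an isolated singularity. The module $M$ is maximal Cohen--Macaulay of rank one and needs $d$ generators. It defines a nontrivial line bundle $E$ that becomes trivial on $U_T$.

For $d=2$ we have $R\cong W(k)[[y,z]]/(py-z^2)$. Thus Theorem~\ref{main} and Corollary~\ref{torsors} fail for complete intersections of dimension two. For $d=4$ they fail for a Gorenstein ring with isolated singularity.

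Theorem~\ref{rigid} also fails for the latter ring. By \eqref{hyper}, the complex $F^0\to F^1\to F^2$ is exact and remains so after tensoring with $R^+$. Its cokernel $N$ has $\Tor_1^R(N,R^+)=0$. However $\pd N=\infty$, because $M$ is a third syzygy of $N$.
\end{eg}

\begin{rmk}
The results of \cite{CS} in cohomological degree two and higher, including purity for the Brauer group, are not recovered here. We also do not know whether the assumption on the localizations $M_\p$ can be removed from Theorem~\ref{rigid} in mixed characteristic. It is what makes the complexes split on $U$. That property is needed both for the passage to $p$-adic completions in \eqref{zero} and for the length estimate in Theorem~\ref{engine}.
\end{rmk}

\end{document}
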